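\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\ub}{\mathbf{u}}
\newcommand{\vb}{\mathbf{v}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Non}{\mathcal{N}}
\newcommand{\ul}{\mathrm{ul}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks[3]

\title{Nonlinear stability of viscous film flow down an inclined plane against bounded, nondecaying perturbations}
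\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nonlinear stability theory for a flat viscous film on an inclined plane has so far been confined to localized or periodic perturbations. We remove this restriction for the free-surface Navier-Stokes equations with surface tension in two and three dimensions. Every diffusively spectrally stable film is Lyapunov stable in uniformly local Sobolev spaces, and its thickness obeys an approximate maximum principle for all time. Small periodic perturbations decay, with a smallness threshold that does not depend on the period. We verify the spectral assumption for horizontal layers, for gentle slopes, and for thin films on any nonvertical slope. The proof rests on a positivity principle for translation-invariant systems with one neutral mode. It holds in every dimension, needs neither monotonicity nor a special form of the nonlinearity, and is obtained by propagating a gradient bound for the logarithm of the distance to a nearby equilibrium.

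\paragraph*{Keywords.} Falling films; free-surface Navier-Stokes equations; nonlinear stability; nonlocalized perturbations; uniformly local Sobolev spaces; maximum principle\\
\textbf{Mathematics Subject Classification (2020).} 35B35; 35B50; 35Q30; 35R35; 76E17
\end{abstract}

\section{Introduction}

This paper concerns a layer of viscous incompressible fluid running down an infinite inclined plane. The fluid occupies the region $0<y<h(x,t)$, where $x\in\R^d$ and $d\in\{1,2\}$. In units where density, viscosity and reference depth equal one, its velocity $\vb=(\vb_\parallel,\vb_\perp)\in\R^d\times\R$ and pressure $p$ satisfy
\begin{align}\label{NS}
\begin{aligned}
\partial_t\vb+\vb\cdot\nabla\vb-\Delta\vb+\nabla p&=\gamma\eb_1-g\eb_\perp,\qquad \dv\vb=0 &&\text{for }0<y<h,\\
\Sigma(\vb,p)N&=\sigma H N,\qquad \partial_th=\vb\cdot N &&\text{for }y=h,\\
\vb&=0&&\text{for }y=0.
\end{aligned}
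\end{align}
Here $\Sigma(\vb,p)=\nabla\vb+\nabla\vb^\top-pI$ is the stress, $N=(-\nabla_xh,1)$ is the upward normal and $H=\dv_x(\nabla_xh/|N|)$ is the curvature. The constants $\gamma\in\R$ and $g>0$ are the components of gravity along and across the plane, and $\sigma>0$ is the surface tension. The case $\gamma=0$ is the classical problem of viscous surface waves. System~\eqref{NS} has a family of flat steady states, the \emph{Nusselt flows}
\begin{align}\label{Nusselt}
h=1+m,\qquad \vb=\big(U(y)+\gamma my\big)\eb_1,\qquad p=g(1+m-y),\qquad U(y):=\gamma\big(y-\tfrac12y^2\big).
\end{align}

The linear stability theory of these flows goes back to Benjamin~\cite{Benjamin} and Yih~\cite{Yih}. On the nonlinear level, small solutions of finite energy over a horizontal bottom exist globally by the work of Beale~\cite{Beale}; see~\cite{GuoTice} for the case without surface tension. The initial value problem on an incline was treated by Teramoto~\cite{Teramoto}. For two-dimensional flow, Nishida, Teramoto and Win~\cite{NTW} proved exponential stability against periodic perturbations at small Reynolds number and slope, and Uecker~\cite{Uecker} showed that localized perturbations decay like self-similar solutions of Burgers' equation. Tice~\cite{Tice} proved asymptotic stability in three dimensions for periodic perturbations and small $\gamma$, with thresholds that depend on the periods. Ueno, Shiraishi and Iguchi~\cite{USI} obtained two-dimensional estimates that are uniform in the wavelength. These are global in time if the amplitude is at most of the order of the inverse wavelength, and otherwise reach only the time scale on which the wave steepens. Recently, Yu~\cite{Yu} treated long two-dimensional periodic films with thickness variations of order one in the absence of gravity.

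All of these results work in $L^2$-based spaces on the whole domain or on a period cell. They do not decide whether a film on a long plate withstands a disturbance that is weak everywhere but present everywhere. Such a disturbance need not decay. Long waves steepen and form bores, and traveling bores joining different Nusselt flows do exist~\cite{StevensonTice}.

For periodic patterns and fronts, a stability theory based on $L^\infty$-estimates has been developed in~\cite{HdRS,deRijk,AdR,dRvW}. There the bounded quantity is a phase. Its derivative, which plays the role of the Burgers variable, decays by diffusive smoothing, and the critical nonlinearity can be removed by the Cole-Hopf transform. In the film problem the Burgers variable is the thickness itself. It does not decay, and its primitive may grow linearly.

In this paper we prove that spectrally stable Nusselt flows are nevertheless nonlinearly stable against all small bounded perturbations. To our knowledge this was open in both two and three dimensions, even for $\gamma=0$.

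\subsection{Assumptions on the flat film and its spectrum}

Let $\Omega=\R^d\times(0,1)$, with coordinates $(x,z)$. The linearization of~\eqref{NS} about the Nusselt flow of depth one, with inhomogeneity $F=(f_1,f_2,f_3)$, reads
\begin{align}\label{lin}
\begin{aligned}
\partial_tV+U\partial_1V+U'V_\perp\eb_1-\Delta V+\nabla Q&=f_1,\qquad\dv V=0&&\text{in }\Omega,\\
\Sigma(V,Q)\eb_\perp-\gamma\eta\eb_1+(g-\sigma\Delta_x)\eta\,\eb_\perp&=f_2&&\text{for }z=1,\\
\partial_t\eta+\tfrac\gamma2\partial_1\eta-V_\perp&=f_3&&\text{for }z=1,\\
V&=0&&\text{for }z=0.
\end{aligned}
\end{align}
A \emph{normal mode} is a solution of~\eqref{lin} with $F=0$ of the form $\re^{\lambda t+\ri\xi\cdot x}(V(z),\eta,Q(z))$, where $\lambda\in\C$, $\xi\in\R^d$, $V\in H^2(0,1)$, $Q\in H^1(0,1)$ and $(V,\eta)\neq0$. Our only hypothesis is \emph{diffusive spectral stability}.
\begin{itemize}
\item[(D)] There is a constant $c_D>0$ such that $\Re\lambda\le-c_D\min\{1,|\xi|^2\}$ for every normal mode.
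\end{itemize}
For long waves, (D) amounts to the Benjamin-Yih condition, which in our units is $2\gamma^2<5g$. We do not use this fact. Instead, we prove the following sufficient condition in Appendix~\ref{app:spec}.

\begin{proposition}\label{p:spec}
There is an absolute constant $c_0>0$ such that {\upshape(D)} holds whenever $g,\sigma>0$ and $|\gamma|\le c_0\min\{1,\sqrt g\}$.
\end{proposition}

For a film of depth $h_*$ and kinematic viscosity $\nu_*$, under gravity $g_*$ and at inclination $\varphi\in[0,\frac\pi2)$, one has $(\gamma,g)=g_*h_*^3\nu_*^{-2}(\sin\varphi,\cos\varphi)$. So Proposition~\ref{p:spec} covers every film on a sufficiently gentle slope, and every sufficiently thin film on a given nonvertical slope.

\subsection{Main result}

We first fix coordinates. Choose $\chi\in C_c^\infty(\R^d)$, supported in $[-1,1]^d$ and positive on $(-1,1)^d$, whose translates $\chi_j=\chi(\cdot-j)$, $j\in\Z^d$, sum to one. In particular $\int\chi=1$. With $\eta=h-1$, put
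\[
\bar\eta(x,z,t)=\int_{\R^d}\chi(x')\,\eta\big(x-(1-z)x',t\big)\,\de x',\qquad\Theta=z(1+\bar\eta).
\]
For small $\eta$, the map $(x,z)\mapsto(x,\Theta)$ takes $\Omega$ onto the fluid domain. Following Beale~\cite{Beale}, we transform the perturbation so that it stays divergence free:
\begin{align}\label{chart}
\ub=(\vb-U\eb_1)|_{y=\Theta},\qquad V=\big(\Theta_z\ub_\parallel,\ \ub_\perp-\nabla_x\Theta\cdot\ub_\parallel\big),\qquad Q=p|_{y=\Theta}-g(1-\Theta).
\end{align}
We write $w=(V,\eta)$ and $W=(V,\eta,Q)$. The Nusselt flows~\eqref{Nusselt} become
\[
w^m=\big(\gamma m(1+m)^2z\,\eb_1,\ m\big),\qquad W^m=(w^m,gm).
\]

Let $\Hc^k$ be the space of functions whose $x$-derivatives of order at most two lie in $H^k(\Omega)$. We use the same symbols for scalar and vector-valued functions and set
\begin{gather*}
X=\big\{(V,\eta)\in\Hc^1\times H^4(\R^d):\dv V=0,\ V|_{z=0}=0\big\},\qquad \mathbb E=\mathbb A\times\mathbb B\times L^2(0,1;\Hc^1),\\
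\mathbb A=H^1(0,1;\Hc^0)\cap L^2(0,1;\Hc^2),\qquad
\mathbb B=H^1\big(0,1;H^{7/2}(\R^d)\big)\cap L^2\big(0,1;H^{9/2}(\R^d)\big).
\end{gather*}
In any of these spaces we write $[f]_j=\|\chi_jf\|$. The associated \emph{uniformly local} space, marked by the subscript $\ul$, consists of the functions that obey the same constraints and have finite norm $\|f\|_\ul=\sup_j[f]_j$. For instance, $w$ is small in $X_\ul$ if $h-1$ is small in $H^4_\ul$ and the field $\vb-U\eb_1$ is divergence free, vanishes at the bottom and is small in $H^3_\ul$. A \emph{global solution} is a strong solution of~\eqref{NS} with $w$ locally continuous in time and $W(\cdot+n)\in\mathbb E_\ul$ for all $n\in\mathbb N_0$.

\begin{theorem}\label{t:main}
Let $d\in\{1,2\}$ and assume {\upshape(D)}. There are constants $\epsilon_0,M>0$ such that every $w_0=(V_0,\eta_0)\in X_\ul$ with $E_0:=\|w_0\|_\ul<\epsilon_0$ is the initial value of a global solution of~\eqref{NS} satisfying
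\begin{align}\label{e:stab}
\sup_{t\ge0}\|w(t)\|_{X_\ul}+\sup_{n\in\mathbb N_0}\|W(\cdot+n)\|_{\mathbb E_\ul}\le ME_0.
\end{align}
It is the only such solution for which the left-hand side is at most $M\epsilon_0$, and it has the following properties.
\begin{itemize}
\item[(i)] Let $\beta=\sup_j[w_0-w^{\eta_0(j)}]_j$ be the local distance of $w_0$ from the family of Nusselt flows. Then
\[
\inf\eta_0-M\beta\le\eta(x,t)\le\sup\eta_0+M\beta\qquad\text{for all }x\in\R^d,\ t\ge0.
\]
\item[(ii)] The limits $m^-=\lim_{t\to\infty}\inf_x\eta(x,t)$ and $m^+=\lim_{t\to\infty}\sup_x\eta(x,t)$ exist. They are approached on flat plateaus of diverging size: there are $j_\pm(t)\in\Z^d$ such that
\[
\lim_{t\to\infty}\big[w(t)-w^{m^\pm}\big]_{j_\pm(t)+k}=0\qquad\text{for every }k\in\Z^d.
\]
\item[(iii)] If $w_0$ is periodic with respect to some lattice of full rank in $\R^d$, and $\bar m$ is the mean of $\eta_0$, then $\|w(t)-w^{\bar m}\|_\ul\to0$ as $t\to\infty$.
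\end{itemize}
\end{theorem}

Theorem~\ref{t:main} admits almost periodic data, bounded random data, and data connecting different depths, none of which are covered by~\cite{Beale,NTW,Uecker,Tice,USI}. For periodic data, both the admissible slopes and the basin of attraction are independent of the period, in contrast to~\cite{NTW,Tice}. Unlike those works, we give no rate of convergence. For general data there is no convergence to a single Nusselt flow, because different limits at $x_1=\pm\infty$ persist for all time by estimate~\eqref{e:local} below.

To illustrate (i), take $\eta_0(x)=\eta_*(\delta x)$, where $\eta_*$ is small in $L^\infty$ and has bounded derivatives. Let $V_0$ be the divergence-free field whose tangential part is that of $w^{\eta_0(x)}$. Then $\beta=O(\delta)$, so the thickness stays within $O(\delta)$ of its initial range forever. The amplitude is independent of $\delta$, and the bound holds beyond the steepening time at which the long-wave estimates of~\cite{USI} end.

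\subsection{Strategy of proof and main challenges}

The difficulty is already visible in the model equation
\[
\partial_tu+\partial_1(u^2)=\Delta u+\partial_1^3u-\Delta^2u.
\]
For bounded data of size $\epsilon$, iterating the Duhamel formula gives control up to times of order $\epsilon^{-2}$. Without the last two terms the maximum principle would take over. With them there is no comparison principle, and they cannot be treated as errors that are integrable in time, since they do not decay inside a bore.

We recover comparison with \emph{constant} states. The difference $v$ between the solution and a slightly thinner Nusselt flow is initially close to a positive multiple $\rho$ of the neutral mode. Although the linear Green's function is not positive, after $T\gg1$ time steps it is positive up to a tail of size $\re^{-bT}$. This tail is harmless as long as the Cole-Hopf type variable $S=-\log\rho$ has a small gradient. If we look back from a given point over a time $T\approx S$, then the tail and the \emph{entire} nonlinearity produce only a relative error of size $\re^{-cS}$.

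The main challenge is to reproduce the gradient bound on $S$ with no loss, since any loss would accumulate over infinite time. We propagate a bound of the form $|\nabla S|\le\kappa(1-1/S)$, which is stricter where $\rho$ is larger. The value of $\rho$ at a point is essentially an average of its earlier values. If most of it comes from places where $\rho$ was much larger, it inherits their stricter bound. Otherwise a fixed fraction comes from places where $\rho$ was at most comparable, and the gradient of that fraction is $O(T^{-1/2}\rho)$ by diffusive smoothing. In both cases the gain is algebraic in $S$ and beats the exponentially small error.

Several ingredients are known. Diffusive smoothing was used as a substitute for localization in~\cite{HdRS,deRijk}. Uniformly local Sobolev spaces are due to Kato~\cite{Kato}, and they control regularity in the $L^\infty$-stability argument of~\cite{AdR}. Our resolvent estimate is a version of Beale's~\cite{Beale}. The Green's function bounds follow the saddle point and spectral methods of probability theory~\cite{Richter,Nagaev}; for kernels that change sign, see~\cite{Thomee,RSC,CF}. Logarithmic gradient bounds for positive solutions of the heat equation go back to Li and Yau~\cite{LiYau} and Hamilton~\cite{Hamilton}, whose proofs use the maximum principle. That suitable slowly decaying data can stay positive under a sign-changing kernel is known for the biharmonic heat equation~\cite{GMO}. The new step is the nonlinear positivity principle, Proposition~\ref{p:pos}.

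\subsection{Outline}

Section~\ref{s:res} contains the resolvent estimate. In~\S\ref{s:lin} we solve~\eqref{lin} in uniformly local spaces, write its time-one map as a convolution on $\Z^d$, and split off the positive part of its powers. In~\S\ref{s:iter} we bring the nonlinear problem into the same form. In~\S\ref{s:stab} we prove the positivity principle, a general stability theorem and Theorem~\ref{t:main}. We discuss extensions in~\S\ref{s:disc}. Appendix~\ref{app:spec} proves Proposition~\ref{p:spec}.

\paragraph*{Notation.} We write $A\lesssim B$ if $A\le CB$ with a constant that is independent of the variables under consideration. In~\S\S\ref{s:lin}--\ref{s:iter} the decay rate $b>0$ may be decreased finitely many times. Points $j,k\in\Z^d$ are \emph{neighbors} if $|j-k|=1$. For $\iota\in\Z^d$ with $|\iota|=1$ we put $\nabla_\iota v(j)=v(j+\iota)-v(j)$.

\section{Resolvent analysis}\label{s:res}

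In this section $\xi\in\R^d\setminus\{0\}$ is fixed, $\nabla=(\ri\xi,\partial_z)$ and $\mu=(1+|\xi|^2)^{1/2}$. We denote the norm and inner product of $L^2(0,1)$ by $\|\cdot\|$ and $(\cdot,\cdot)$. All estimates are uniform in $\xi$. For $\nu\ge1$ we have the trace inequality
\begin{align}\label{e:trace}
\nu^{1/2}|Z(1)|\lesssim|Z|_\nu:=\nu\|Z\|+\|\partial_zZ\|.
\end{align}
Define
\[
\mathcal V_\xi=\{Z\in H^1(0,1):\dv Z=0,\ Z(0)=0\},\qquad a(V,Z)=\tfrac12\big(\nabla V+\nabla V^\top,\nabla Z+\nabla Z^\top\big).
\]
Korn's inequality on a unit cube with one clamped face, applied to $\re^{\ri\xi\cdot x}Z(z)$, shows that $a(Z,Z)$ is comparable to $|Z|_\mu^2$ on $\mathcal V_\xi$.

We also need a test field. Let $\zeta_0$ be smooth with $\zeta_0(0)=1$ and $\zeta_0=0$ on $[\frac12,\infty)$, and put $\zeta_\mu(z)=\zeta_0(\mu(1-z))$. Then
\begin{align}\label{e:test}
Z^\xi=\big(\ri\xi|\xi|^{-2}\partial_z\zeta_\mu,\ \zeta_\mu\big)\in\mathcal V_\xi,\qquad Z^\xi_\perp(1)=1,\qquad|Z^\xi|_\mu\lesssim\mu^{3/2}|\xi|^{-1}.
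\end{align}

\subsection{Recovering the pressure}

\begin{lemma}\label{l:press}
Let $f\in L^2(0,1)$ and $s\in\C^{d+1}$. Suppose that $V\in\mathcal V_\xi$ satisfies $a(V,Z)=(f,Z)+s\cdot\overline{Z(1)}$ for all $Z\in\mathcal V_\xi$. Then $V\in H^2(0,1)$, there is a unique $Q\in H^1(0,1)$ with $-\Delta V+\nabla Q=f$ and $\Sigma(V,Q)\eb_\perp|_{z=1}=s$, and
\[
\|\partial_z^2V\|+|Q|_\mu\lesssim\|f\|+\mu|V|_\mu+\mathbf 1_{\{|\xi|\le1\}}|s|.
\]
\end{lemma}
\begin{proof}
The divergence maps $\{Z\in H^1:Z(0)=0\}$ onto $L^2$. Hence there is a unique $Q\in L^2$ such that the identity holds for all such $Z$ after subtracting $(Q,\dv Z)$ on the left. Put $A=\|f\|+\mu|V|_\mu$. Since $\partial_z^2V_\perp=-\ri\xi\cdot\partial_zV_\parallel$, the normal component of the differential equation gives $\|\partial_zQ\|\lesssim A$. The tangential component is
\begin{align}\label{e:tang}
\ri\xi Q=f_\parallel-|\xi|^2V_\parallel+\partial_z^2V_\parallel.
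\end{align}
It gives $V\in H^2$, and the boundary condition follows on integrating by parts. It remains to bound $\mu\|Q\|$.

If $|\xi|\le1$, we use $Q(1)=-2\ri\xi\cdot V_\parallel(1)-s_\perp$ and the bound on $\partial_zQ$. If $|\xi|>1$, we test~\eqref{e:tang} with $\ri\xi|\xi|^{-1}\zeta Q$, where $\zeta=\min\{1,4\mu z,4\mu(1-z)\}$. This gives $\mu\int\zeta|Q|^2\lesssim A\|Q\|+\mu^{-1}A^2$. As $\|Q\|^2\lesssim\int\zeta|Q|^2+\mu^{-2}\|\partial_zQ\|^2$, we conclude that $\mu\|Q\|\lesssim A$.
\end{proof}

\subsection{The resolvent estimate}

\begin{proposition}\label{p:res}
There is $\lambda_0\ge1$ such that, for $\Re\lambda\ge\lambda_0$, the problem obtained from~\eqref{lin} by replacing $(\partial_t,\nabla_x)$ with $(\lambda,\ri\xi)$ is uniquely solvable. With $\nu=(|\lambda|+\mu^2)^{1/2}$, its solution satisfies
\begin{align}\label{e:res}
\nu|V|_\nu+\|\partial_z^2V\|+|Q|_\mu+\mu^{3/2}(\mu+|\lambda|)|\eta|\lesssim B:=\|f_1\|+\nu^{1/2}|f_2|+\mu^{3/2}|f_3|.
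\end{align}
\end{proposition}
\begin{proof}
We first treat, for $\Re\lambda\ge1$ and $V\in\mathcal V_\xi$, the principal part
\begin{align}\label{e:model}
\lambda V-\Delta V+\nabla Q=f_1,\qquad\Sigma(V,Q)\eb_\perp|_{z=1}+\sigma\mu^2\eta\eb_\perp=f_2,\qquad\lambda\eta-V_\perp(1)=f_3.
\end{align}
After elimination of $\eta$, its weak form is
\[
a_\lambda(V,Z):=\lambda(V,Z)+a(V,Z)+\frac{\sigma\mu^2}{\lambda}V_\perp(1)\overline{Z_\perp(1)}=(f_1,Z)+\Big(f_2-\frac{\sigma\mu^2}\lambda f_3\eb_\perp\Big)\cdot\overline{Z(1)}.
\]
We have $\Re a_\lambda(V,V)\ge a(V,V)$. If $|\lambda|\ge\frac12\mu^2$, the boundary term in $a_\lambda(V,V)$ is $O(a(V,V))$, so also $|\lambda|\|V\|^2\lesssim|a_\lambda(V,V)|$. Hence $|V|_\nu^2\lesssim|a_\lambda(V,V)|$ in all cases, and the Lax-Milgram lemma gives a unique solution.

If $|\lambda|\ge\frac12\mu^2$, the right-hand side is $O(\nu^{-1}B|Z|_\nu)$ by~\eqref{e:trace}. Otherwise $|\xi|>1$ and $\nu$ is comparable to $\mu$. In that case $\widetilde V=V+f_3Z^\xi$ satisfies
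\[
a_\lambda(\widetilde V,Z)=(f_1,Z)+f_2\cdot\overline{Z(1)}+f_3\big(\lambda(Z^\xi,Z)+a(Z^\xi,Z)\big)=O(\nu^{-1}B|Z|_\nu)
\]
by~\eqref{e:test}. In both cases $\nu|V|_\nu\lesssim B$. The last equation in~\eqref{e:model} then gives $\mu^{3/2}|\lambda\eta|\lesssim B$. Lemma~\ref{l:press} bounds $\|\partial_z^2V\|+|Q|_\mu$. Finally, the normal stress condition and~\eqref{e:trace} give $\mu^{5/2}|\eta|\lesssim B$. This proves~\eqref{e:res} for~\eqref{e:model}.

The full problem is~\eqref{e:model} with $\lambda$ replaced by $\lambda+\frac\ri2\gamma\xi_1$, which changes the weights only by bounded factors, and with $f_1$ and $f_2$ replaced by
\[
f_1-\ri\xi_1\big(U-\tfrac\gamma2\big)V-U'V_\perp\eb_1\qquad\text{and}\qquad f_2+\gamma\eta\eb_1+(\sigma-g)\eta\eb_\perp.
\]
The new terms contribute to $B$ at most $C\nu^{-1}$ times the left-hand side of~\eqref{e:res}. For large $\lambda_0$, a Neumann series completes the proof.
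\end{proof}

\section{Semigroup decomposition and linear estimates}\label{s:lin}

\subsection{The linear problem in uniformly local spaces}

We take inhomogeneities from the space
\[
\mathbb F=L^2(0,1;\Hc^0)\times\mathbb G\times L^2\big(0,1;H^{7/2}(\R^d)\big),\qquad\mathbb G=H^{1/4}\big(0,1;H^2(\R^d)\big)\cap L^2\big(0,1;H^{5/2}(\R^d)\big).
\]
We use the following facts, in which $\partial$ stands for any spatial derivative of first order.
\begin{itemize}
\item[(F1)] $\mathbb A\subset C([0,1];\Hc^1)$ and $\mathbb B\subset C([0,1];H^4)$. If $\eta\in\mathbb B$, then $\bar\eta,\partial\bar\eta\in\mathbb A$ and $\partial_t\bar\eta\in L^2(0,1;\Hc^1)$.
\item[(F2)] Multiplication is bounded from $\Hc^1\times\Hc^0$ to $\Hc^0$. Hence $\mathbb A$ is an algebra, its elements are multipliers on $L^2(0,1;\Hc^0)$, and $\partial f\,\partial\tilde f\in L^2(0,1;\Hc^0)$ for $f,\tilde f\in\mathbb A$.
\item[(F3)] For $f,\tilde f\in\mathbb A$, the traces at $z=1$ of $f$, $\partial f$ and $\tilde f\partial f$ lie in $\mathbb G$. The trace of $f$ also lies in $L^2(0,1;H^{7/2})$.
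\end{itemize}
The embedding, interpolation and trace theorems behind these statements are in~\cite[Chapter~4, \S2]{LM}; the two extra $x$-derivatives are removed by applying $1-\Delta_x$. The extension $\eta\mapsto\bar\eta$ has symbol $\hat\chi((1-z)\xi)$ and so gains half a derivative, which gives the second part of (F1). Fact (F2) holds because $H^2(\R^d)$ is an algebra and $\Hc^1\subset L^\infty_zH^2_x$. For (F3), note that $\tilde f$ is a multiplier on $\mathbb A$ and on $L^2(0,1;\Hc^0)$, hence on the interpolation space $H^{1/2}(0,1;\Hc^0)\cap L^2(0,1;\Hc^1)$. This space contains $\partial f$ and has traces in $\mathbb G$.

In particular, each term on the left of~\eqref{lin}, except the trace of $Q$, is bounded from $\mathbb E$ to $\mathbb F$.

\begin{lemma}\label{l:maxreg}
For $w_0\in X$ and $F\in\mathbb F$, problem~\eqref{lin} has a unique solution $W\in\mathbb E$ with $w(0)=w_0$, and $\|W\|_{\mathbb E}\lesssim\|w_0\|_X+\|F\|_{\mathbb F}$.
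\end{lemma}
\begin{proof}
We take the Fourier transform in $x$. For zero data, testing with $V$ gives
\[
\tfrac12\tfrac{\de}{\de t}\big(\|V\|^2+(g+\sigma|\xi|^2)|\eta|^2\big)+a(V,V)\lesssim\|V\|^2+|\eta||V(1)|,
\]
and uniqueness follows from Gr\"onwall's inequality.

To remove the initial value, let $A_\xi$ be the self-adjoint operator defined by the form $a$ on the $L^2$-closure of $\mathcal V_\xi$. Put $V^0=\re^{-tA_\xi}V_0$ and $\eta^0=\re^{-t\mu}\eta_0$. Then $\int_0^\infty\|\partial_tV^0\|^2\,\de t=\frac12a(V_0,V_0)$ and $a(V^0,Z)=-(\partial_tV^0,Z)$ for $Z\in\mathcal V_\xi$. By Lemma~\ref{l:press}, $\mu|V^0|_\mu+\|\partial_z^2V^0\|\lesssim\|\partial_tV^0\|$. Thus $\|(V^0,\eta^0,0)\|_{\mathbb E}\lesssim\|w_0\|_X$, and after subtracting this triple we may assume $w_0=0$.

Now extend $F$ by zero to $t\in\R$, which is a bounded operation in $H^{1/4}$, and take the Laplace transform. The solution from Proposition~\ref{p:res} is holomorphic in $\lambda$. We multiply~\eqref{e:res} by $\mu^2$ and apply the theorems of Plancherel and Paley-Wiener. This yields a solution that vanishes for $t<0$ and obeys the stated bound.
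\end{proof}

To localize without destroying the divergence condition, we set, for a smooth function $\psi=\psi(x)$,
\[
\psi\odot(V,\eta)=\Big(\psi V-\eb_\perp\int_0^z\nabla_x\psi\cdot V_\parallel\,\de z',\ \psi\eta\Big).
\]
This operation preserves both constraints in the definition of $X$, and $\sum_j\chi_j\odot w=w$.

\begin{proposition}\label{p:ul}
For $w_0\in X_\ul$ and $F\in\mathbb F_\ul$, problem~\eqref{lin} has a unique solution $W=\mathcal S(w_0,F)\in\mathbb E_\ul$ with $w(0)=w_0$. There is $b>0$ such that
\begin{align}\label{e:ul}
[W]_j\lesssim\sum_k\re^{-b|j-k|}\big([w_0]_k+[F]_k\big),\qquad j\in\Z^d.
\end{align}
\end{proposition}
\begin{proof}
Let $W\in\mathbb E_\ul$ be a solution and let $\psi(x)=\exp(-b(1+|x-j|^2)^{1/2})$ with $0<b\le1$. Each derivative of $\psi$ of positive order is $O(b\psi)$. The triple $(\psi\odot w,\psi Q)$ lies in $\mathbb E$ and differs from $\psi W$ by $O(b\|\psi W\|_{\mathbb E})$. It solves~\eqref{lin} with inhomogeneity $\psi F$ plus terms that contain a derivative of $\psi$. None of these terms involves the trace of $Q$, so their norm in $\mathbb F$ is $O(b\|\psi W\|_{\mathbb E})$. By Lemma~\ref{l:maxreg},
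\[
\|\psi W\|_{\mathbb E}\lesssim\|\psi w_0\|_{\Hc^1\times H^4}+\|\psi F\|_{\mathbb F}+b\|\psi W\|_{\mathbb E}.
\]
For small $b$ this gives~\eqref{e:ul}, and hence uniqueness. For existence, we sum the solutions with data $(\chi_k\odot w_0,\chi_kF)$. The series converges locally by~\eqref{e:ul}.
\end{proof}

\subsection{Lattice representation and Floquet-Bloch spectrum}

Let $\mathcal L(t)$ be the solution semigroup of~\eqref{lin} with $F=0$ on $X_\ul$. Let $Y\subset X$ be the closed subspace of elements supported in $\{x\in[-1,1]^d\}$. We pass between $X_\ul$ and $\ell^\infty(\Z^d;Y)$ by the maps
\[
(\mathcal Jw)(j)=\chi\odot w(\cdot+j),\qquad\mathcal Ru=\sum_ju(j)(\cdot-j).
\]
They satisfy $\mathcal R\mathcal J=I$ and
\begin{align}\label{e:JR}
\|(\mathcal Jw)(j)\|\lesssim\sum_{|k-j|<2}[w]_k,\qquad[\mathcal Ru]_j\lesssim\sum_{|k-j|<2}\|u(k)\|.
\end{align}
By Proposition~\ref{p:ul}, $\mathcal J\mathcal L(1)\mathcal R$ is convolution with the kernel $K^0(j)v=\chi\odot(\mathcal L(1)v)(\cdot+j)$.

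For any kernel $K$ on $\Z^d$ whose values are bounded operators on a real Banach space, put
\[
\|K\|_b=\sum_j\re^{b|j|}\|K(j)\|,\qquad\widehat K(\theta)=\sum_j\re^{-\ri j\cdot\theta}K(j),
\]
where $\widehat K(\theta)$ acts on the complexified space. We call $K$ \emph{diffusive} if it has these three properties:
\begin{itemize}
\item $\|K\|_b<\infty$ for some $b>0$;
\item $1$ is an isolated, algebraically simple eigenvalue of $\widehat K(0)$, and the rest of the spectrum lies in the open unit disc;
\item the spectral radius of $\widehat K(\theta)$ is at most $\re^{-c|\theta|^2}$ for some $c>0$ and all $\theta\in[-\pi,\pi]^d$.
\end{itemize}

\begin{lemma}\label{l:diff}
Assume {\upshape(D)}. Then $K^0$ is diffusive.
\end{lemma}
\begin{proof}
Exponential decay follows from~\eqref{e:ul}. Let $X_\theta$ consist of the complex-valued $w\in X_\ul$ with $w(\cdot+j)=\re^{\ri j\cdot\theta}w$ for all $j\in\Z^d$. For $v\in Y$ put $v^\theta=\sum_j\re^{-\ri j\cdot\theta}v(\cdot+j)\in X_\theta$. Then $\widehat K^0(\theta)v=\chi\odot\mathcal L(1)v^\theta$, while $(\chi\odot w)^\theta=w$ for $w\in X_\theta$. So $\widehat K^0(\theta)$ is similar to the direct sum of $\mathcal L(1)|_{X_\theta}$ and a zero operator.

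On $X_\theta$ the semigroup is strongly continuous. Moreover, $\mathcal L(1)$ is compact there. Indeed, orbits with bounded initial values form a precompact set in $L^2(0,1;X_\theta)$ by~\eqref{e:ul} and the Aubin-Lions lemma, and $\|w(1)\|_\ul\lesssim\|w(t)\|_\ul$ for all $t\in[0,1]$. By the spectral mapping theorem for the point spectrum~\cite[Theorem~IV.3.7]{EN}, each nonzero spectral value of $\mathcal L(1)|_{X_\theta}$ therefore equals $\re^\lambda$ for some solution of the form $\re^{\lambda t}w$ with $0\ne w\in X_\theta$. A nonzero Fourier coefficient of $w$ gives a normal mode with $\xi\in\theta+2\pi\Z^d$. Since $|\xi|\ge|\theta|$, hypothesis (D) yields the bound on the spectral radius.

The space $X_0$ splits into two invariant subspaces: the functions with zero mean in $x$, and those independent of $x$. On the first the spectral radius is at most $\re^{-c_D}$. On the second, $V_\perp=0$ and $\eta$ is constant. Moreover, $V_\parallel-\gamma\eta z\eb_1$ solves the heat equation with a Dirichlet condition at $z=0$ and a Neumann condition at $z=1$. This gives the simple eigenvalue $1$, and the remaining spectrum has modulus at most $\re^{-\pi^2/4}$.
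\end{proof}

\subsection{Isolating the positive part of the semigroup}\label{s:cone}

In this subsection $d\ge1$ is arbitrary, $Y$ is any real Banach space and $K^0$ is any diffusive kernel. Write the spectral projection of $\widehat K^0(0)$ for the eigenvalue $1$ as $v\mapsto\ell(v)\phi_*$, where $\ell(\phi_*)=1$. We scale the norm so that $\|\phi_*\|=1$. For $\alpha\in(0,\frac12]$, consider the closed convex cone
\[
\Cc_\alpha=\{v\in Y:\|v-\ell(v)\phi_*\|\le\alpha\ell(v)\}.
\]
Its elements satisfy $\|v\|\le2\ell(v)$. By the triangle inequality there is $c_\alpha>0$ such that
\begin{align}\label{e:absorb}
v\in\Cc_{\alpha/2}\quad\text{and}\quad\|v'\|\le c_\alpha\ell(v)\qquad\Longrightarrow\qquad v+v'\in\Cc_\alpha.
\end{align}

\begin{proposition}\label{p:green}
Fix $\alpha\in(0,\frac12]$. There are $\delta_1,b_1,n_1,C>0$ with the following property. Suppose that $\|K-K^0\|_b\le\delta_1$ and that $1$ is an eigenvalue of $\widehat K(0)$. Then for $n\ge n_1$ the convolution power $G_n=K^{*n}$ splits as $G_n=G_n^++G_n^e$, where
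\begin{gather}
G_n^+(j)\,\Cc_\alpha\subset\Cc_{\alpha/2}\quad\text{for all }j,\qquad G_n^+(j)=0\quad\text{for }|j|>Cn,\label{e:G1}\\
\sum_j\|G_n^+(j)\|\le C,\qquad\sum_j\|\nabla_\iota G_n^+(j)\|\le\frac C{\sqrt n},\qquad\|G_n^e\|_{b_1}\le C\re^{-b_1n}.\label{e:G2}
\end{gather}
Moreover, $\|G_n\|_s\le C\re^{Csn}$ for all $n\ge0$ and $0\le s\le b_1$.
\end{proposition}
\begin{proof}
All estimates below are uniform in $K$. For small $p\in\R^d$, shifting the contour in the Fourier inversion formula gives
\begin{align}\label{e:inv}
G_n(j)=\frac{\re^{-j\cdot p}}{(2\pi)^d}\int_{[-\pi,\pi]^d}\re^{\ri j\cdot\theta}\widehat K(\theta+\ri p)^n\,\de\theta.
\end{align}
For small $\theta$, $p$ and $\delta_1$, the operator $\widehat K(\theta+\ri p)$ has a simple eigenvalue $\re^{\Lambda(p-\ri\theta)}$ near $1$, with spectral projection $\Pi(p-\ri\theta)$. The functions $\Lambda$ and $\Pi$ are holomorphic, they are real for real arguments, and $\Lambda(0)=0$. The Hessian $\nabla^2\Lambda(0)$ is positive definite for $K=K^0$ by the bound on the spectral radius. Hence $\nabla^2\Lambda(p)$ is uniformly positive definite for small $p$ and $\delta_1$.

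Fix $r>0$ so small that $\Re\Lambda(p-\ri\theta)\le\Lambda(p)-c|\theta|^2$ for $|\theta|,|p|\le r$. By compactness and upper semicontinuity of the spectrum, there are $\varrho<1$ and $p_0,\delta_1>0$ such that, for $|p|\le p_0$,
\[
\widehat K(\theta+\ri p)^n=\mathbf 1_{\{|\theta|\le r\}}\re^{n\Lambda(p-\ri\theta)}\Pi(p-\ri\theta)+O(\varrho^n),\qquad\re^{\Lambda(p)}\ge\sqrt\varrho.
\]

\paragraph*{Upper bounds.} Inserting this into~\eqref{e:inv}, we find
\[
\|G_n(j)\|\lesssim n^{-d/2}\re^{n\Lambda(p)-j\cdot p},\qquad\|\nabla_\iota G_n(j)\|\lesssim\big(|p|+n^{-1/2}\big)n^{-d/2}\re^{n\Lambda(p)-j\cdot p}.
\]
Put $\tilde\jmath=j-n\nabla\Lambda(0)$. The exponent is at most $C_1n|p|^2-\tilde\jmath\cdot p$ for some $C_1>0$. We choose $p$ in the direction of $\tilde\jmath$ with $|p|=\min\{p_0,|\tilde\jmath|/(2C_1n)\}$. The exponent is then at most $-c\min\{|\tilde\jmath|^2/n,|\tilde\jmath|\}$. For any fixed $r_1>0$, define
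\[
G_n^+(j)=\mathbf 1_{\{|\tilde\jmath|\le r_1n\}}G_n(j).
\]
Summation over $j$ gives~\eqref{e:G2} for small $b_1$. The support property is clear, and the bound on $\|G_n\|_s$ follows from it and~\eqref{e:G2}.

\paragraph*{Positivity.} Let $|\tilde\jmath|\le r_1n$ with $r_1$ small. By the inverse function theorem there is $p=O(r_1)$ with $\nabla\Lambda(p)=j/n$. For this $p$ the terms linear in $\theta$ cancel in the exponent in~\eqref{e:inv}. Substituting $\theta/\sqrt n$ for $\theta$ and using the Gaussian majorant, we obtain
\[
n^{d/2}\re^{j\cdot p-n\Lambda(p)}G_n(j)=\big((2\pi)^d\det\nabla^2\Lambda(p)\big)^{-1/2}\,\Pi(p)+o(1)
\]
as $n\to\infty$, uniformly in $j$. So, if $r_1,\delta_1$ are small and $n_1$ is large, $G_n(j)$ is a positive multiple of an operator that is as close as we wish to $v\mapsto\ell(v)\phi_*$. Such an operator maps $\Cc_\alpha$ into $\Cc_{\alpha/2}$.
\end{proof}

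\section{Nonlinear iteration scheme and nonlinear estimates}\label{s:iter}

\subsection{The perturbation equation}

In the coordinates~\eqref{chart}, the physical derivatives become $\Dc_i=\partial_i-\Theta_z^{-1}(\partial_i\Theta)\partial_z$ for $i\in\{t,1,\dots,d\}$, and $\Dc_\perp=\Theta_z^{-1}\partial_z$. We write $\Dc=(\Dc_1,\dots,\Dc_d,\Dc_\perp)$. One has $\dv V=\Theta_z\,\Dc\cdot\ub$ in $\Omega$ and $V_\perp=\ub\cdot N$ at $z=1$. Moreover, $U(h)=\frac\gamma2(1-\eta^2)$ and $U'(h)=-\gamma\eta$. Put
\[
\mathbb D=\Dc\ub+\Dc\ub^\top-\gamma\eta(\eb_1\otimes\eb_\perp+\eb_\perp\otimes\eb_1),\qquad\tau_i=\eb_i+\partial_i\eta\,\eb_\perp.
\]
Then~\eqref{NS} is equivalent to the constraints $\dv V=0$ and $V|_{z=0}=0$ together with
\begin{align}\label{e:pert}
\begin{aligned}
\Dc_t\ub+(U(\Theta)\eb_1+\ub)\cdot\Dc\ub+U'(\Theta)\ub_\perp\eb_1-\Dc\cdot\Dc\ub+\Dc Q&=0&&\text{in }\Omega,\\
\tau_i\cdot\mathbb DN=0\quad(1\le i\le d),\qquad|N|^{-2}N\cdot\mathbb DN-Q+g\eta-\sigma H&=0&&\text{for }z=1,\\
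\partial_t\eta+\tfrac\gamma2(1-\eta^2)\partial_1\eta-V_\perp&=0&&\text{for }z=1,
\end{aligned}
\end{align}
where $\ub_\parallel=V_\parallel/\Theta_z$ and $\ub_\perp=V_\perp+\nabla_x\Theta\cdot\ub_\parallel$. The linear part of~\eqref{e:pert} is the left-hand side of~\eqref{lin}. So~\eqref{e:pert} takes the form~\eqref{lin} with $F=\Non(W)$, where $\Non$ collects the terms of higher order.

\begin{lemma}\label{l:nl}
The map $\Non$ is smooth from a ball about $0$ in $\mathbb E_\ul$ into $\mathbb F_\ul$, with $\Non(0)=0$ and $\Non'(0)=0$. For $W$ in this ball,
\begin{align}\label{e:nl}
[\Non''(W)(W_1,W_2)]_j\lesssim\Big(\sum_{|k-j|\le3}[W_1]_k\Big)\Big(\sum_{|k-j|\le3}[W_2]_k\Big).
\end{align}
\end{lemma}
\begin{proof}
First let $W$ be small in $\mathbb E$. By (F1) and (F2), the functions $\Theta-z$, $\nabla_x\Theta$, $\Theta_z^{-1}-1$ and $\ub$ lie in the algebra $\mathbb A$ and depend analytically on $W$. Up to factors from $\mathbb A$ and polynomials in $z$, every term in the first line of~\eqref{e:pert} has one of the forms
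\[
f,\quad\partial f,\quad\partial^2f,\quad\partial_tf,\quad\partial f\,\partial\tilde f,\quad\partial_t\bar\eta\,\partial f,\quad\partial Q,\qquad\text{with }f,\tilde f\in\mathbb A.
\]
These lie in $L^2(0,1;\Hc^0)$. In the second line $Q$ appears only linearly, so its trace does not enter $\Non$. The other terms are traces covered by (F3). This includes $H$, the trace of $\dv_x\big(\nabla_x\bar\eta/(1+|\nabla_x\bar\eta|^2)^{1/2}\big)$. Finally, $\eta^2\partial_1\eta\in L^2(0,1;H^{7/2})$ by (F1). Hence $\Non\colon\mathbb E\to\mathbb F$ is analytic near $0$ and vanishes to second order.

On the support of $\chi_j$, the value of $\Non(W)$ depends only on the restriction of $W$ to $j+[-2,2]^d$. There we may replace $W$ by $\sum_{|k-j|\le3}\chi_kW\in\mathbb E$. This gives the uniformly local statements.
\end{proof}

\subsection{The time-one map}

Call a linear operator $\mathcal T$ between uniformly local spaces \emph{local with bound $B$} if $[\mathcal Tf]_j\le\sum_kt(j-k)[f]_k$ for a sequence $t\ge0$ with $\sum_j\re^{b|j|}t(j)\le B$. Bounds multiply under composition. After decreasing $b$, the solution operator $\mathcal S$ is local.

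\begin{proposition}\label{p:timeone}
There is $r_0>0$ such that, for all sufficiently small $w_0\in X_\ul$, system~\eqref{e:pert} has exactly one solution on $[0,1]$ with $w(0)=w_0$ and $\|W\|_\ul\le r_0$. For all small $m$ it satisfies
\begin{align}
[W-W^m]_j&\lesssim\sum_k\re^{-b|j-k|}[w_0-w^m]_k,\label{e:local}\\
\big[W-W^m-\mathcal S^m(w_0-w^m)\big]_j&\lesssim\sum_k\re^{-b|j-k|}[w_0-w^m]_k^2.\label{e:quad}
\end{align}
Here the linear operators $\mathcal S^m\colon X_\ul\to\mathbb E_\ul$ commute with translations, $\mathcal S^0=\mathcal S(\cdot,0)$, and $\mathcal S^m-\mathcal S^{m'}$ is local with bound $O(|m-m'|)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{p:ul} and Lemma~\ref{l:nl}, the map $W\mapsto\mathcal S(w_0,\Non(W))$ is a contraction on a small ball in $\mathbb E_\ul$. Its fixed point obeys $\|W\|_\ul\lesssim\|w_0\|_\ul$.

Put $\omega=W-W^m$ and $\omega_0=w_0-w^m$. Since $W^m$ is a solution, $\omega=\mathcal S(\omega_0,\mathcal T\omega)$ with $\mathcal T=\int_0^1\Non'(W^m+s\omega)\,\de s$. By~\eqref{e:nl}, $\mathcal T$ is local with a small bound, and a Neumann series gives~\eqref{e:local}.

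In the same way, $\mathcal I^m=(I-\mathcal S(0,\Non'(W^m)\,\cdot))^{-1}$ is local, and $\mathcal I^m-\mathcal I^{m'}$ is local with bound $O(|m-m'|)$. Set $\mathcal S^m=\mathcal I^m\mathcal S(\cdot,0)$. Then $\omega-\mathcal S^m\omega_0=\mathcal I^m\mathcal S(0,R)$, where
\[
R=\Non(W^m+\omega)-\Non(W^m)-\Non'(W^m)\omega,\qquad[R]_j\lesssim\sum_{|k-j|\le3}[\omega]_k^2.
\]
Now~\eqref{e:quad} follows from~\eqref{e:local} and the Cauchy-Schwarz inequality.
\end{proof}

For small $u\in\ell^\infty(\Z^d;Y)$, define $\Psi(u)=\mathcal Jw(1)$, where $w$ is the solution with $w(0)=\mathcal Ru$. Put $\phi(m)=\chi\odot w^m$. Evaluating the $(V,\eta)$-components of $\mathcal S^m$ at $t=1$ and composing with $\mathcal J$ and $\mathcal R$ gives a local operator that commutes with shifts, that is, a convolution with a kernel $K^m$. Lemma~\ref{l:diff}, Proposition~\ref{p:timeone} and~\eqref{e:JR} now give the following.

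\begin{corollary}\label{c:A}
Assume {\upshape(D)}. The map $\Psi$, defined near $0$ in $\ell^\infty(\Z^d;Y)$, has these properties.
\begin{itemize}
\item[\upshape(A1)] There is a $C^2$-curve $m\mapsto\phi(m)\in Y$ with $\phi(0)=0$ and $\phi'(0)\ne0$, such that the constant sequences $\phi(m)$ are fixed points of $\Psi$.
\item[\upshape(A2)] There are $b>0$ and kernels $K^m$ with $\|K^0\|_b<\infty$ and $\|K^m-K^{m'}\|_b\lesssim|m-m'|$, such that
\[
\big\|\Psi(\phi(m)+v)(j)-\phi(m)-(K^m*v)(j)\big\|\lesssim\sum_k\re^{-b|j-k|}\|v(k)\|^2
\]
for all $j\in\Z^d$ and all small $m$ and $v$.
\item[\upshape(A3)] The kernel $K^0$ is diffusive.
\end{itemize}
\end{corollary}

\section{Nonlinear stability argument}\label{s:stab}

In the first two subsections $d\ge1$ is arbitrary, $Y$ is any real Banach space, and $\Psi$ is any map satisfying (A1)--(A3). Taking $v=\phi(m')-\phi(m)$ in (A2) and letting $m'\to m$ gives $\widehat K^m(0)\phi'(m)=\phi'(m)$. Hence Proposition~\ref{p:green} applies to $K^m$ for small $m$, and we may take $\phi_*=\phi'(0)$ in~\S\ref{s:cone}.

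\subsection{A nonlinear positivity principle}

We allow the reference state to drift slowly. This costs little and will give the long-time asymptotics.

\begin{proposition}\label{p:pos}
Let $\alpha\in(0,\frac12]$ and $C_0>0$. There is $\delta>0$ such that the following holds for every $n_*\in\mathbb N_0$. Let $m_n\in\R$ and $v_n\in\ell^\infty(\Z^d;Y)$ satisfy $|m_n|\le\delta$ and $\|v_n\|_\infty\le\delta$ for $0\le n\le n_*$. For $n<n_*$, suppose that
\begin{align}\label{e:iter}
\begin{gathered}
v_{n+1}=K^{m_n}*v_n+r_n,\qquad\|r_n(j)\|\le C_0\sum_k\re^{-b|j-k|}\|v_n(k)\|^2,\\
|m_{n+1}-m_n|\le\inf_j\|v_n(j)\|^2.
\end{gathered}
\end{align}
Suppose also that there are numbers $t_j>0$ with
\begin{align}\label{e:init}
\|v_0(j)-t_j\phi_*\|\le\delta t_j,\qquad|t_k-t_j|\le\delta t_j\quad\text{for all neighbors }j,k.
\end{align}
Then, for $0\le n\le n_*$ and all neighbors $j,k$,
\begin{align}\label{e:pos}
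v_n(j)\in\Cc_\alpha,\qquad0<\ell(v_n(k))\le(1+\alpha)\,\ell(v_n(j)).
\end{align}
\end{proposition}
\begin{proof}
We choose, in this order, a small $\kappa\in(0,\alpha]$, a large $L$, a large integer $n_2\ge\max\{n_1,2\}$, and a small $\delta\le\kappa$. Constants $C$ do not depend on these four parameters, nor on $n_*$. Write $v\preceq v'$ if $v'-v\in\Cc_\alpha$, and put
\[
\rho_n(j)=\ell(v_n(j)),\qquad S_n(j)=-\log\rho_n(j),\qquad q(S)=\kappa\Big(1-\frac1S\Big).
\]
We take $\delta$ so small that $S_n(j)\ge n_2$ whenever $\rho_n(j)>0$. On $[2,\infty)$ the function $q$ is increasing and concave, with $\frac\kappa2\le q<\kappa$. We prove by induction on $n$ that
\begin{align}\label{e:ind}
\rho_n(j)>0,\qquad v_n(j)\in\Cc_\alpha,\qquad\nabla_\iota v_n(j)\preceq q(S_n(j))\,v_n(j)\qquad\text{for all }j\in\Z^d,\ |\iota|=1.
\end{align}
Applying $\ell$ to the last inequality gives~\eqref{e:pos}.

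\paragraph*{Short times.} By~\eqref{e:init} we have $t_j\le C\delta$ and $|\log(t_k/t_j)|\le C\delta|k-j|$. Also $\widehat K^{m_n}(0)\phi_*=\phi_*+O(\delta)$. So finitely many steps of~\eqref{e:iter} give $v_n(j)=t_j(\phi_*+o(1))$ as $\delta\to0$, uniformly in $j$ and $n\le n_2$. By~\eqref{e:absorb}, for small $\delta$ this implies~\eqref{e:ind} for $n\le n_2$, as well as
\begin{align}\label{e:time0}
\nabla_\iota v_0(j)\preceq\tfrac\kappa4v_0(j).
\end{align}
From now on let $n_2<n\le n_*$, and assume~\eqref{e:ind} at all earlier times.

\paragraph*{Bounds in space and time.} Let $\tau<n$. Using~\eqref{e:ind} for both $\iota$ and $-\iota$, we get $|\nabla_\iota S_\tau|\le\kappa$. The vector $\kappa v_\tau(j)-\nabla_\iota v_\tau(j)$ lies in $\Cc_\alpha$, and $\ell$ takes a value at most $2\kappa\rho_\tau(j)$ on it. Hence $\|\nabla_\iota v_\tau(j)\|\le6\kappa\rho_\tau(j)$. Summing along lattice paths, we obtain for small $\kappa$
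\[
\|v_\tau(k)-v_\tau(j)\|\le C\kappa|k-j|\re^{C\kappa|k-j|}\rho_\tau(j),\qquad\|r_\tau(j)\|\le C\rho_\tau(j)^2.
\]
Since $\ell\circ\widehat K^{m_\tau}(0)=\ell+O(\delta)$, the recursion gives $|\rho_{\tau+1}(j)-\rho_\tau(j)|\le C\kappa\rho_\tau(j)$. Therefore $\rho_n>0$, and
\begin{align}\label{e:lip}
|S_\tau(k)-S_n(j)|\le C\kappa\big(|k-j|+n-\tau\big)\qquad\text{for }\tau<n\text{ and }j,k\in\Z^d.
\end{align}

\paragraph*{The Duhamel formula on a logarithmic time interval.} Fix $j$ and $\iota$, and abbreviate
\[
\rho=\rho_n(j),\qquad S=S_n(j),\qquad T=\min\{n,\lceil S\rceil\}\ge n_2,\qquad s=n-T.
\]
Let $G_\tau$ denote the convolution powers of $K^{m_s}$. Then
\[
v_n=G_T*v_s+\sum_{\tau=s}^{n-1}G_{n-1-\tau}*\tilde r_\tau,\qquad\tilde r_\tau=r_\tau+(K^{m_\tau}-K^{m_s})*v_\tau.
\]
By~\eqref{e:iter} and~\eqref{e:lip}, $|m_\tau-m_s|\le CT\re^{C\kappa T}\rho^2$. It follows that $\|\tilde r_\tau(k)\|\le CT\re^{C\kappa(T+|k-j|)}\rho^2$. Put $b_2=\frac12\min\{b_1,1\}$ and note that $\rho\le\re^{1-T}$. For small $\kappa$, Proposition~\ref{p:green} and~\eqref{e:lip} yield
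\begin{align}\label{e:duh}
v_n=G_T^+*v_s+E,\qquad\|E(j')\|\le C\re^{C\kappa T}\big(\re^{-b_1T}\rho+T^2\rho^2\big)\le C\re^{-b_2T}\rho\quad\text{for }|j'-j|\le1.
\end{align}
This completes the choice of $\kappa$.

By~\eqref{e:G1}, the vectors $a_k=G_T^+(j-k)v_s(k)$ and their sum $A$ lie in $\Cc_{\alpha/2}$. For large $n_2$, estimate~\eqref{e:duh} gives $|\ell(A)-\rho|\le\frac1{10}\rho$, and then~\eqref{e:absorb} gives $v_n(j)=A+E(j)\in\Cc_\alpha$. It remains to show that the vector
\[
\Xi:=q(S)v_n(j)-\nabla_\iota v_n(j)=q(S)A-\sum_kG_T^+(j-k)\nabla_\iota v_s(k)+E'
\]
lies in $\Cc_\alpha$. Here $E'=q(S)E(j)-\nabla_\iota E(j)$, so $\|E'\|\le C\re^{-b_2T}\rho$. We use repeatedly that the operators $G_T^+(j-k)$ preserve the order $\preceq$.

If $s=0$, then~\eqref{e:time0} gives $\Xi\succeq\frac\kappa4A+E'$, which lies in $\Cc_\alpha$ for large $n_2$ by~\eqref{e:absorb}. So assume $s>0$, in which case $T=\lceil S\rceil$. Let
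\[
I=\{k\in\Z^d:S_s(k)\ge S-L\}
\]
be the set of sites where $\rho_s(k)\le\re^L\rho$. We distinguish two cases.

\paragraph*{Gain from larger values.} Suppose that $\sum_{k\in I}\ell(a_k)\le\frac12\rho$. By~\eqref{e:ind} at time $s$ and the concavity of $q$,
\[
\Xi\succeq\sum_k\big(q(S)-q(S_s(k))\big)a_k+E'\succeq\frac\kappa{S^2}\bigg(\sum_k(S-S_s(k))_+\,a_k-\sum_k(S_s(k)-S)_+\,a_k+\frac{S^2}\kappa E'\bigg).
\]
The first sum in the bracket lies in $\Cc_{\alpha/2}$, and $\ell$ takes a value at least $L\sum_{k\notin I}\ell(a_k)\ge\frac13L\rho$ on it. Since $\|a_k\|\le2\|G_T^+(j-k)\|\re^{-(S_s(k)-S)}\rho$, the second sum has norm at most $C\rho$ by~\eqref{e:G2}. The last term has norm at most $C\kappa^{-1}T^2\re^{-b_2T}\rho$, which is at most $\rho$ for large $n_2$. If $L$ is large, then~\eqref{e:absorb} gives $\Xi\in\Cc_\alpha$.

\paragraph*{Gain from diffusive smoothing.} Suppose that $\sum_{k\in I}\ell(a_k)>\frac12\rho$. Define the cut-off
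\[
\zeta(k)=\min\Big\{1,\ \tfrac1L\big(S_s(k)-S+2L\big)_+\Big\}.
\]
It satisfies $\zeta=1$ on $I$, $|\nabla_\iota\zeta|\le\kappa/L$ and $\|\zeta v_s\|_\infty\le2\re^{2L}\rho$. Outside $I$ we have $q(S_s(k))\le q(S)$, and $0\preceq v_s(k+\iota)\preceq2v_s(k)$ holds everywhere. Therefore
\[
\nabla_\iota v_s=\nabla_\iota(\zeta v_s)+(1-\zeta)\nabla_\iota v_s-(\nabla_\iota\zeta)\,v_s(\cdot+\iota)\preceq\nabla_\iota(\zeta v_s)+q(S)\mathbf 1_{I^c}v_s+\frac{2\kappa}Lv_s.
\]
Moving the difference in the first term onto the kernel, we arrive at
\[
\Xi\succeq q(S)\sum_{k\in I}a_k-\frac{2\kappa}LA-\big((\nabla_\iota G_T^+)*(\zeta v_s)\big)(j)+E'.
\]
The first term lies in $\Cc_{\alpha/2}$, and $\ell$ takes a value at least $\frac14\kappa\rho$ on it. By~\eqref{e:G2}, the other terms together have norm at most $C(\kappa L^{-1}+\re^{2L}n_2^{-1/2})\rho$. Taking first $L$ and then $n_2$ large, we again get $\Xi\in\Cc_\alpha$ from~\eqref{e:absorb}. This closes the induction.
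\end{proof}

\subsection{Stability of a curve of constant states}

We now trap the solution between two constant states and let them move towards each other.

\begin{theorem}\label{t:abs}
Assume {\upshape(A1)--(A3)} and let $\alpha\in(0,\frac12]$. There are $\epsilon,M_1>0$ with the following property. Let $0<\beta\le\epsilon$ and $u_0\in\ell^\infty(\Z^d;Y)$. Suppose that there are numbers $\bar m_j\in[-\epsilon,\epsilon]$ with
\[
\|u_0(j)-\phi(\bar m_j)\|\le\beta,\qquad|\bar m_j-\bar m_k|\le\beta\qquad\text{for all neighbors }j,k.
\]
Then $u_n=\Psi^n(u_0)$ is defined for all $n\in\mathbb N_0$. There are a nondecreasing sequence $m_n^-$ and a nonincreasing sequence $m_n^+>m_n^-$, starting from
\[
m_0^-=\inf_j\bar m_j-M_1\beta,\qquad m_0^+=\sup_j\bar m_j+M_1\beta,
\]
such that $v_n^\pm=\pm(\phi(m_n^\pm)-u_n)$ satisfy~\eqref{e:pos} for all $n$, and
\begin{align}\label{e:abs}
\|v_n^\pm\|_\infty\le4(m_0^+-m_0^-),\qquad\sum_{n=0}^\infty\inf_j\|v_n^\pm(j)\|^2<\infty.
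\end{align}
In particular, taking $\bar m_j=0$, we have $\sup_n\|u_n\|_\infty\lesssim\|u_0\|_\infty$ for all small $u_0$.
\end{theorem}
\begin{proof}
Define $m_{n+1}^\pm=m_n^\pm\mp\inf_j\|v_n^\pm(j)\|^2$. As long as all quantities are small, (A1) and (A2) show that both pairs $(m_n^\pm,v_n^\pm)$ satisfy~\eqref{e:iter} with a fixed $C_0$. The change $\phi(m_{n+1}^\pm)-\phi(m_n^\pm)$ is included in $r_n$. Let $\delta$ be the constant from Proposition~\ref{p:pos}.

The numbers $t_j^\pm=|\bar m_j-m_0^\pm|$ are at least $M_1\beta$. Hence, for neighbors $j,k$,
\[
\|v_0^\pm(j)-t_j^\pm\phi_*\|\le\big(M_1^{-1}+C(1+M_1)\epsilon\big)t_j^\pm,\qquad|t_j^\pm-t_k^\pm|\le M_1^{-1}t_j^\pm.
\]
So~\eqref{e:init} holds if $M_1=2/\delta$ and $\epsilon$ is small.

Suppose that $|m_\tau^\pm|\le\delta$ and $\|v_\tau^\pm\|_\infty\le\delta$ for all $\tau\le n$, which is true for $n=0$. Then Proposition~\ref{p:pos} gives~\eqref{e:pos} at time $n$, and
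\[
0<\ell(v_n^-(j))+\ell(v_n^+(j))=\ell(\phi(m_n^+))-\ell(\phi(m_n^-)).
\]
We may assume that $\frac12\le(\ell\circ\phi)'\le2$ on $[-\delta,\delta]$. It follows that $m_0^-\le m_n^-<m_n^+\le m_0^+$, and that the first bound in~\eqref{e:abs} holds at time $n$. Thus $u_n$, $m_n^\pm$ and $v_n^\pm$ are $O((1+M_1)\epsilon)$, with a constant independent of $n$. For small $\epsilon$, the iterate $u_{n+1}$ is therefore defined, and $|m_{n+1}^\pm|$ and $\|v_{n+1}^\pm\|_\infty$ are at most $\delta$. This closes the induction. The series in~\eqref{e:abs} converges because $m_n^\pm$ are monotone and bounded.
\end{proof}

\subsection{Application to the film}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $u_0=\mathcal Jw_0$ and $\bar m_j=\eta_0(j)$. Then $|\bar m_j|\lesssim E_0$ and $\beta\lesssim E_0$. Since $\chi$ is positive on $[-\frac12,\frac12]^d$, we have $|\eta_0-\bar m_j|\lesssim\beta$ on the cube $j+[-\frac12,\frac12]^d$. Hence $|\bar m_j-\bar m_k|\lesssim\beta$ for neighbors, and~\eqref{e:JR} gives $\|u_0(j)-\phi(\bar m_j)\|\lesssim\beta$. If $\beta=0$, then $w_0$ is a Nusselt flow and there is nothing to prove. Otherwise, by Corollary~\ref{c:A}, we can apply Theorem~\ref{t:abs} with a fixed multiple of $\beta$, and with a small $\alpha$ to be chosen below.

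\paragraph*{Global existence.} We obtain $\sup_n\|u_n\|_\infty\le M_\alpha E_0$, where $M_\alpha$ denotes constants that may depend on $\alpha$. Because $\mathcal R\mathcal J=I$, the solutions from Proposition~\ref{p:timeone} with initial values $\mathcal Ru_n$ join to a global solution with $\mathcal Jw(n)=u_n$. Estimate~\eqref{e:stab} follows from~\eqref{e:local} with $m=0$ and from (F1). Uniqueness follows from Proposition~\ref{p:timeone} once $M\epsilon_0\le r_0$.

\paragraph*{Bounds on the thickness.} Fix $n$ and $j$, and put $\rho=\ell(v_n^-(j))$ and $m'=m_n^-+\rho$. By~\eqref{e:pos} and Taylor's theorem,
\[
\|u_n(k)-\phi(m')\|\le\|v_n^-(k)-\rho\phi_*\|+M_\alpha E_0\rho\le\Big(C\alpha(1+|k-j|)\re^{C\alpha|k-j|}+M_\alpha E_0\Big)\rho,
\]
where $C$ is independent of $\alpha$. For small $\alpha$, estimates~\eqref{e:JR} and~\eqref{e:local} give $[w(t)-w^{m'}]_j\le(C\alpha+M_\alpha E_0)\rho$ for $t\in[n,n+1]$. We fix $\alpha$, and then $\epsilon_0$, so small that this implies
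\begin{align}\label{e:barrier}
m_n^-+\tfrac12\rho\le\eta(x,t)\le m_n^-+\tfrac32\rho\qquad\text{for }x\in j+[-\tfrac12,\tfrac12]^d,\ t\in[n,n+1].
\end{align}
The same argument applies to $v_n^+$. Thus $m_0^-\le m_n^-<\eta<m_n^+\le m_0^+$ on $\R^d\times[n,n+1]$, which proves~(i).

\paragraph*{Long-time behavior.} Let $m^\pm=\lim_nm_n^\pm$. By~\eqref{e:abs} there are $j_n\in\Z^d$ with $\ell(v_n^-(j_n))\to0$. Then~\eqref{e:barrier} shows that $\inf_x\eta(x,t)\to m^-$. Moreover, \eqref{e:pos} and~\eqref{e:local} give
\[
\sup_{t\in[n,n+1]}\big[w(t)-w^{m_n^-}\big]_{j_n+k}\lesssim\re^{C\alpha|k|}\,\ell(v_n^-(j_n))\to0
\]
for each $k$. The supremum is treated in the same way. This proves~(ii).

Finally, let $w_0$ be periodic. Translations change the uniformly local norms by at most a fixed factor, so for small $\epsilon_0$ uniqueness implies that the solution has the same periods. By (ii), $w(t)-w^{m^-}$ tends to zero on a moving ball that contains a period cell, and hence in $X_\ul$. The last equation in~\eqref{e:pert} and the identity $V_\perp|_{z=1}=-\dv_x\int_0^1V_\parallel\,\de z$ show that the mean of $\eta$ is conserved. So $m^-=\bar m$, which proves~(iii).
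\end{proof}

\section{Discussion and outlook}\label{s:disc}

\subsection{Applicability to other dissipative problems}

Theorem~\ref{t:abs} is a principle of linearized stability in $L^\infty$ for a curve of constant states with no spectral gap. It uses neither a conservation law, nor convexity of a flux, nor an entropy. As an example outside fluid mechanics, consider any scalar finite difference scheme on $\Z^d$ that is given by a $C^2$-function of finitely many neighboring values and preserves constants. If its amplification factor at a constant state has modulus at most $\re^{-c|\theta|^2}$, then (A1)--(A3) hold with $Y=\R$. That state is therefore nonlinearly stable in the maximum norm, uniformly in time, whether or not the scheme is monotone.

\subsection{Open problems}

We have verified (D) only in the range of Proposition~\ref{p:spec}. Between that range and the Benjamin-Yih threshold, Theorem~\ref{t:main} is conditional on the spectrum. Surface tension is essential for our local theory, and the case $\sigma=0$ would need a way to handle the loss of regularity of the surface.

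Theorem~\ref{t:main}(i) gives the uniform bound needed to study the long-wave limit past steepening. We do not prove that the thickness converges to the entropy solution of the kinematic wave equation $\partial_th+\frac\gamma3\partial_1(h^3)=0$. Finally, our cone is built around a single neutral direction. Systems with several neutral modes, such as films carrying a surfactant, lie outside the method.

\appendix

\section{Verification of the spectral assumption}\label{app:spec}

\begin{proof}[Proof of Proposition~\ref{p:spec}]
We use the notation of~\S\ref{s:res}. Implicit constants are now independent of $\gamma$, $g$ and $\sigma$. Modes with $\xi=0$ satisfy $\Re\lambda\le0$ by the last paragraph of the proof of Lemma~\ref{l:diff}. So let $\xi\ne0$, and put
\[
\gamma_*=c_0\min\{1,\sqrt g\},\qquad g_\xi=g+\sigma|\xi|^2,\qquad\tilde\lambda=\lambda+\tfrac\ri2\gamma\xi_1,\qquad\mathcal BV=\ri\xi_1UV+U'V_\perp\eb_1,
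\]
with $c_0\le1$. A normal mode satisfies $\tilde\lambda\eta=V_\perp(1)$ and
\begin{align}\label{e:weak}
\lambda(V,Z)+(\mathcal BV,Z)+a(V,Z)=\eta\big(\gamma\overline{Z_1(1)}-g_\xi\overline{Z_\perp(1)}\big),\qquad Z\in\mathcal V_\xi.
\end{align}
The divergence condition gives $|V_\perp(z)|\le|\xi|\|V\|$, and therefore $\|\mathcal BV\|\le2\gamma_*|\xi|\|V\|$. Let $L$ be a large absolute constant.

\paragraph*{Fast modes.} Suppose that $|\tilde\lambda|\ge L\gamma_*|\xi|$. Then $|\eta|\le\|V\|/(L\gamma_*)$, so $V\ne0$. Taking $Z=V$ in~\eqref{e:weak}, we find
\[
\Re\lambda\,\big(\|V\|^2+g_\xi|\eta|^2\big)+a(V,V)=\Re\big(\gamma\eta\overline{V_1(1)}-(\mathcal BV,V)\big)\le C(L^{-1}+c_0)\,a(V,V).
\]
We fix $L$ large and take $c_0$ small, so that the right-hand side is at most $\frac12a(V,V)$. Since $\|V\|^2+g_\xi|\eta|^2\le C(g,\sigma)\,a(V,V)$, we obtain $\Re\lambda\le-c(g,\sigma)<0$.

\paragraph*{Slow modes.} Suppose that $|\tilde\lambda|<L\gamma_*|\xi|$. Then $f=-\lambda V-\mathcal BV$ satisfies $\|f\|\lesssim\gamma_*|\xi|\|V\|$. Let $P\in\mathcal V_\xi$ be the steady response to a unit normal stress, defined by $a(P,Z)=\overline{Z_\perp(1)}$ for all $Z\in\mathcal V_\xi$. Put $\varpi^2=a(P,P)=P_\perp(1)$. Then $|Z_\perp(1)|\le\varpi\,a(Z,Z)^{1/2}$, and~\eqref{e:test} gives
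\begin{align}\label{e:mob}
|\xi|\mu^{-3/2}\lesssim\varpi.
\end{align}
The antilinear map $Z\mapsto(-\overline{Z_\parallel},\overline{Z_\perp})$ preserves $\mathcal V_\xi$ and conjugates the form $a$. By uniqueness it fixes $P$, so $P_1(1)$ is purely imaginary.

We take $Z=V$ in~\eqref{e:weak}, absorb $(f,V)$ for small $c_0$, and use~\eqref{e:trace}. This gives
\[
a(V,V)^{1/2}\lesssim\big(\gamma_*\mu^{-1/2}+g_\xi\varpi\big)|\eta|.
\]
In particular $\eta\ne0$. By~\eqref{e:mob} and the inequality $\gamma_*^2\le c_0g_\xi$,
\[
\|f\|\lesssim\gamma_*|\xi|\mu^{-1}a(V,V)^{1/2}\lesssim(\gamma_*^2+\gamma_*g_\xi)\,\varpi|\eta|\lesssim c_0g_\xi\varpi|\eta|.
\]
Now take $Z=P$ in~\eqref{e:weak}. Since $a(V,P)=V_\perp(1)=\tilde\lambda\eta$ and $\|P\|\lesssim\varpi$, we get
\[
\tilde\lambda=\gamma\overline{P_1(1)}-g_\xi\varpi^2+\eta^{-1}(f,P),\qquad|\eta^{-1}(f,P)|\lesssim c_0g_\xi\varpi^2.
\]
For small $c_0$ it follows that $\Re\lambda\le-\frac12g_\xi\varpi^2$. By~\eqref{e:mob}, this is at most $-c(g,\sigma)\min\{1,|\xi|^2\}$. The two cases together prove (D).
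\end{proof}

\begin{thebibliography}{99}
\bibitem{AdR} J.~Alexopoulos and B.~de Rijk. Nonlinear stability of periodic wave trains in the FitzHugh-Nagumo system against fully nonlocalized perturbations. arXiv:2409.17859.
\bibitem{Beale} J.~T. Beale. Large-time regularity of viscous surface waves. \emph{Arch. Rational Mech. Anal.}, 84:307--352, 1984.
\bibitem{Benjamin} T.~B. Benjamin. Wave formation in laminar flow down an inclined plane. \emph{J. Fluid Mech.}, 2:554--574, 1957.
\bibitem{CF} J.-F. Coulombel and G.~Faye. Generalized Gaussian bounds for discrete convolution powers. arXiv:2012.09437.
\bibitem{deRijk} B.~de Rijk. Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\mathrm{ub}}$-perturbations. arXiv:2205.04272.
\bibitem{dRvW} B.~de Rijk and J.~van Winden. Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations. arXiv:2601.05832.
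\bibitem{EN} K.-J. Engel and R.~Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.
\bibitem{GMO} H.-C. Grunau, N.~Miyake, and S.~Okabe. Positivity of solutions to the Cauchy problem for linear and semilinear biharmonic heat equations. arXiv:2005.10975.
\bibitem{GuoTice} Y.~Guo and I.~Tice. Decay of viscous surface waves without surface tension. arXiv:1011.5179.
\bibitem{Hamilton} R.~S. Hamilton. A matrix Harnack estimate for the heat equation. \emph{Comm. Anal. Geom.}, 1:113--126, 1993.
\bibitem{HdRS} B.~Hilder, B.~de Rijk, and G.~Schneider. Nonlinear stability of periodic roll solutions in the real Ginzburg-Landau equation against $C_{\mathrm{ub}}^m$-perturbations. arXiv:2201.12156.
\bibitem{Kato} T.~Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. \emph{Arch. Rational Mech. Anal.}, 58:181--205, 1975.
\bibitem{LiYau} P.~Li and S.-T. Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.}, 156:153--201, 1986.
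\bibitem{LM} J.-L. Lions and E.~Magenes. \emph{Non-Homogeneous Boundary Value Problems and Applications, Vol.~II}. Springer, 1972.
\bibitem{Nagaev} S.~V. Nagaev. Some limit theorems for stationary Markov chains. \emph{Theory Probab. Appl.}, 2:378--406, 1957.
\bibitem{NTW} T.~Nishida, Y.~Teramoto, and H.~A. Win. Navier-Stokes flow down an inclined plane: downward periodic motion. \emph{J. Math. Kyoto Univ.}, 33:787--801, 1993.
\bibitem{RSC} E.~Randles and L.~Saloff-Coste. Convolution powers of complex functions on $\Z^d$. arXiv:1507.03501.
\bibitem{Richter} W.~Richter. Local limit theorems for large deviations. \emph{Theory Probab. Appl.}, 2:206--220, 1957.
\bibitem{StevensonTice} N.~Stevenson and I.~Tice. Gravity driven traveling bore wave solutions to the free boundary incompressible Navier-Stokes equations. Preprint, 2025.
\bibitem{Teramoto} Y.~Teramoto. The initial value problem for viscous incompressible flow down an inclined plane. \emph{Hiroshima Math. J.}, 15:619--643, 1985.
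\bibitem{Thomee} V.~Thom\'ee. Stability of difference schemes in the maximum-norm. \emph{J. Differential Equations}, 1:273--292, 1965.
\bibitem{Tice} I.~Tice. Asymptotic stability of shear-flow solutions to incompressible viscous free boundary problems with and without surface tension. arXiv:1708.02141.
\bibitem{Uecker} H.~Uecker. Self-similar decay of spatially localized perturbations of the Nusselt solution for the inclined film problem. \emph{Arch. Ration. Mech. Anal.}, 184:401--447, 2007.
\bibitem{USI} H.~Ueno, A.~Shiraishi, and T.~Iguchi. Uniform estimates for the flow of a viscous incompressible fluid down an inclined plane in the thin film regime. arXiv:1411.0089.
\bibitem{Yih} C.-S. Yih. Stability of liquid flow down an inclined plane. \emph{Phys. Fluids}, 6:321--334, 1963.
\bibitem{Yu} H.~Yu. Global existence and the long-wave limit for Navier-Stokes films with order-one thickness variations. arXiv:2612.28400.
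\end{thebibliography}

\end{document}
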